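\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\II}{\mathcal I}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\MM}{\mathsf M}
\newcommand{\VV}{\mathbf V}
\newcommand{\Gr}{\mathrm{Gr}_m(\R^d)}
\newcommand{\restr}{\mathbin{\llcorner}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\conv}{co}
\DeclareMathOperator{\diag}{diag}
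\numberwithin{equation}{section}

\title[Content bounds for measures satisfying PDEs]{Content bounds for measures satisfying a PDE of any order and the failure of the endpoint estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that a measure satisfies a linear PDE of any order and that its polar lies in a compact convex set avoiding the $m$-dimensional wave cone. We bound its mass on every Borel set by a power of the $m$-dimensional Hausdorff content, or of the integral-geometric measure. This extends results of De Philippis, Gennaioli, Pigati and Rindler for first-order operators and sets of $\sigma$-finite $\HH^m$-measure. The proof also yields the Vanishing Mass Conjecture for every order and every $m$. We then answer their question on the endpoint exponent $m/(m-1)$. For $D\times d$ matrix fields it is valid in general only if $d=1$ or $m=d=D=2$, and it fails even for integral varifolds under the condition (AC1).
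\end{abstract}

\maketitle

\section{Introduction}

A linear PDE limits the directions in which a measure can concentrate. Let $V,W$ be finite-dimensional Euclidean spaces, and consider on $\R^d$ an operator of order $k\ge1$ together with its symbol,
\[
\A:=\sum_{|\alpha|=k}\A_\alpha\partial^\alpha,\qquad
\mathbb A(\xi):=\sum_{|\alpha|=k}\xi^\alpha\A_\alpha,\qquad \A_\alpha\in\Lin(V,W).
\]
De Philippis and Rindler~\cite{DR16} proved that the polar of the singular part of an $\A$-free measure lies in the wave cone $\bigcup_{\xi\ne0}\Ker\mathbb A(\xi)$. By~\cite{ADHR19}, on sets that are null for $\HH^m$, or just for the integral-geometric measure $\II^m$, the polar lies in the smaller cone
\[
\Lambda^m_\A:=\bigcap_{\pi\in\Gr}\ \bigcup_{\xi\in\pi\setminus\{0\}}\Ker\mathbb A(\xi).
\]

Quantitative versions of these theorems assume that the polar stays in a convex set away from the cone. For $m=d$, special or narrow convex sets were treated in~\cite{S18,ADHRS24,GRS24,AA26}. Gennaioli and Rindler~\cite{GR26} reached arbitrary convex cones for $k=1$, through their heat flow proof of Bouchitt\'e's Vanishing Mass Conjecture for first-order operators. For $k\ge2$ the best general criterion known to us is that of Arroyo-Rabasa and Aussedat~\cite{AA26}, which requires constant rank and a small aperture.

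For general $m$, the closest work is that of De Philippis, Gennaioli, Pigati and Rindler~\cite{DGPR26}, which followed the anisotropic Michael--Simon inequalities of~\cite{DP26,FT26}. For $k=1$, a measure $\mu=\theta\HH^m\restr M$, and $X$ with values in a compact convex set disjoint from $\Lambda^m_\A$, they proved
\begin{equation}\label{eq:old}
\mu(\R^d)\le C\,\HH^m(M)^{1/m}\,|\A(X\mu)|(\R^d).
\end{equation}
They also showed that $\theta\in L^{p,\infty}$ for some $p>1$, and asked whether one can take $p=m/(m-1)$.

This paper has two aims. The first is to quantify the theorem of~\cite{ADHR19} for operators of every order and for arbitrary Borel sets. The second is to answer the endpoint question in all dimensions.

\subsection*{Disclosure on AI usage.} This paper was produced by an AI model and has not been refereed.

\subsection{Setting and main results}

Fix an integer $1\le m\le d$, and normalize $\A$ so that each $\A_\alpha$ has operator norm at most $1$. For $v\in V$ and $\pi\in\Gr$ put
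\[
e(v,\pi):=\min_{\xi\in\pi,\,|\xi|=1}|\mathbb A(\xi)v|,\qquad e_m(v):=\max_{\pi}e(v,\pi).
\]
Then $\Lambda^m_\A=\{e_m=0\}$. For the row-wise divergence, $e_m$ is the $m$-th singular value. We measure the PDE constraint at scale $r>0$ by
\[
[\sigma]_r:=\inf\Bigl\{\sum_{|\beta|<k}r^{k-|\beta|}|f_\beta|(\R^d)\ :\ \A\sigma=\sum_{|\beta|<k}\partial^\beta f_\beta,\ \ f_\beta\text{ finite measures}\Bigr\}.
\]
Thus $[\sigma]_r\le r^k|\A\sigma|(\R^d)$, but lower-order terms and multiplication by cut-offs are allowed too. We write $\HH^m_\infty$ for the Hausdorff content and set
\[
h_m(E):=\min\{\HH^m_\infty(E),\II^m(E)\},\qquad
\MM\mu(x):=\sup_{s>0}\frac{\mu(B_s(x))}{s^m}.
\]

\begin{theorem}\label{thm:main}
Let $\K\subset V$ be nonempty, compact and convex, with
\[
\lambda:=\min_{v\in\K}e_m(v)>0,\qquad\Lambda:=\max_{v\in\K}|v|.
\]
There exist $\varepsilon\in(0,1)$ and $C$, depending only on $d,k,\lambda,\Lambda$, with the following property. Let $\mu$ be a finite positive measure, let $X:\R^d\to\K$ be Borel, and suppose that $\sigma:=X\mu$ has $[\sigma]_1<\infty$. Then, for all Borel sets $E$ and all $r,t>0$,
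\begin{align}
\mu(E)&\le C\Bigl(\frac{h_m(E)}{r^m}\Bigr)^{\varepsilon}\bigl(\mu(\R^d)+[\sigma]_r\bigr),\label{eq:content}\\
\mu(\{\MM\mu>t\})&\le C\Bigl(\frac{\mu(\R^d)}{t\,r^m}\Bigr)^{\varepsilon}\bigl(\mu(\R^d)+[\sigma]_r\bigr).\label{eq:maximal}
\end{align}
If $\A\sigma$ is a finite measure and $\mu$ is concentrated on a Borel set $M$ with $h_m(M)<\infty$, then
\begin{equation}\label{eq:mass}
\mu(\R^d)\le C\,h_m(M)^{k/m}\,|\A\sigma|(\R^d).
\end{equation}
\end{theorem}

Since $h_m\le C\HH^m$, the bound~\eqref{eq:mass} contains~\eqref{eq:old}. It is stronger already for $k=1$ and $m<d$, as $h_m$ is finite on every bounded set. The bound~\eqref{eq:maximal} controls the density ratios at all scales at once.

\begin{rmk}\label{rmk:Lp}
Suppose that $\mu\restr M=\theta\HH^m\restr M$. The set $E:=M\cap\{\theta>u\}$ satisfies $u\HH^m(E)\le\mu(E)\le\mu(\R^d)$. So~\eqref{eq:content} gives, with $p:=1+\varepsilon$,
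\[
\|\theta\|_{L^{p,\infty}(\HH^m\restr M)}^p\le Cr^{-m(p-1)}\mu(\R^d)^{p-1}\bigl(\mu(\R^d)+[\sigma]_r\bigr).
\]
This is the weak-$L^p$ estimate of~\cite{DGPR26}, now for every order. For $m=d$ it gives higher integrability with no smallness or constant-rank assumption.
\end{rmk}

Without any convex constraint, the same proof describes sequences that concentrate on thin sets. Let $\mathcal P$ be the weakly* compact set of probability measures on the unit sphere of $V$.

\begin{theorem}\label{thm:seq}
Let $\sigma_n$ be $V$-valued measures with $|\sigma_n|(\R^d)=1$ and $\sup_n[\sigma_n]_1<\infty$. Suppose that there are Borel sets $E_n$ with $\HH^m_\infty(E_n)\to0$ and $|\sigma_n|(E_n)\to1$, and that
\[
\nu_n:=\Bigl(\frac{\mathrm d\sigma_n}{\mathrm d|\sigma_n|}\Bigr)_\#|\sigma_n|\ \overset{*}{\rightharpoonup}\ \nu\quad\text{in }\mathcal P.
\]
Then $\nu=\int_{\mathcal P}\nu'\dd P(\nu')$ for a probability measure $P$ concentrated on those $\nu'\in\mathcal P$ whose barycenter lies in $\Lambda^m_\A$.
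\end{theorem}

For $m=d$, the sets $E_n$ exist whenever the $\sigma_n$ are functions on a fixed bounded set that tend to zero in measure. The theorem is then the Vanishing Mass Conjecture, in its whole-space form, which was proved for $k=1$ in~\cite{GR26}. For $m<d$ it is a sequential version of~\cite{ADHR19}, of the kind sought in the introduction of~\cite{DGPR26}.

We turn to the exponent. Let $\A=\diver$ act on $\R^{D\times d}$, with $D\ge d$. Call $(\K,\mu,X)$ \emph{admissible} if $\K$ is a compact convex set of matrices of rank at least $m$, the measure $\mu=\theta\HH^m\restr M$ is finite, $X$ takes values in $\K$, and $\diver(X\mu)$ is a finite measure. For $m=1$ we read $L^{m/(m-1),\infty}$ as $L^\infty$.

\begin{theorem}\label{thm:endpoint}
If $d=1$ or $m=d=D=2$, then every admissible triple satisfies
\[
\|\theta\|_{L^{m/(m-1),\infty}(\HH^m\restr M)}\le C(\K)\,|\diver(X\mu)|(\R^d).
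\]
In all other dimensions this fails. More precisely, there is an admissible triple with $M$ bounded, $\HH^m(M)<\infty$ and $\theta\notin L^{p,\infty}(\HH^m\restr M)$ in each of the following cases:
\begin{enumerate}[(i)]
\item $m<d$, for every $p>1$;
\item $m=d\ge2$, for every $p>D/(D-1)$;
\item $m=d=D\ge3$, for some $p<d/(d-1)$.
\end{enumerate}
\end{theorem}

In particular, for $d\ge2$ neither the exponent $p$ of~\cite{DGPR26} nor our $\varepsilon$ can be chosen independently of $\lambda,\Lambda$. Case (iii) contrasts with symmetric positive matrices, for which the endpoint follows from Serre's inequality~\cite{S18}.

\subsection{Anisotropic integrands and Michael--Simon inequality}

Let $F:\Gr\to(0,\infty)$ be of class $\mathrm C^1$. Write $\Pi_P$ for the orthogonal projection onto $P$. Graph coordinates identify the tangent space of $\Gr$ at $P$ with the matrices $Z=\Pi_{P^\perp}Z\Pi_P$. The first variation of an $m$-varifold $\VV$ is then
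\[
\langle\delta^F\VV,Y\rangle=\int B_F(P):DY(x)\dd\VV(x,P),\qquad B_F(P)=F(P)\Pi_P+\nabla F(P);
\]
see~\cite{DDG18}. Condition (AC1) asks that all matrices in the convex hull $\K_F$ of the range of $B_F$ have rank at least $m$. The full atomic condition (AC) of~\cite{DDG18} also asks that the rank be $m$ only for trivial convex combinations.

Disintegrate $\VV$ over its weight $|\VV|$ and set $X(x):=\int B_F\dd\VV_x\in\K_F$. Then $\diver(X|\VV|)=-\delta^F\VV$. Under (AC1), Theorem~\ref{thm:main} therefore applies to every varifold with finite mass and first variation, rectifiable or not. It gives~\eqref{eq:maximal} for $\mu=|\VV|$, and
\[
|\VV|(\R^d)\le C(F)\,h_m(M)^{1/m}\,|\delta^F\VV|(\R^d)
\]
whenever $|\VV|$ is concentrated on $M$ and $h_m(M)<\infty$. One might hope that the special form of $B_F$ restores the endpoint exponent. It does not.

\begin{theorem}\label{thm:varifold}
Let $1\le m<d$ and $p>1$. There exist a smooth integrand $F$ satisfying (AC1) and a compactly supported integral $m$-varifold $\VV$, with $|\VV|$ and $|\delta^F\VV|$ finite, whose multiplicity is not in $L^{p,\infty}(\HH^m)$. Moreover, $\VV$ is $F$-stationary in $B_1(0)$ and $s^{-m}|\VV|(B_s(0))\to\infty$ as $s\to0$.
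\end{theorem}

\begin{rmk}
In codimension one our integrands are not convex. Condition (AC1) is open in $\mathrm C^1$, so it does not imply convexity, contrary to a side remark in~\cite[Section~1.2]{DGPR26} that is not used in the proofs there. We do not decide whether the endpoint holds under (AC), or for convex integrands in codimension one. Nor do we determine the best exponent for a given $\K$.
\end{rmk}

\subsection{Strategy of proof}

We replace the heat flow of~\cite{GR26,DGPR26} by a stopping-time argument of John--Nirenberg type. A set of very small content lies inside a long chain of nested open sets, each one thin relative to the Whitney balls of the previous one.

At each step we split $\mu$ by a Whitney partition of unity. If the barycenter of $X$ is far from $\Lambda^m_\A$, then either a definite amount of mass misses the open set, or the barycenters of the pieces have a definite variance. To see this we project onto an $m$-plane and use a weak-type multiplier estimate, as in~\cite{DR16,ADHR19}. The new point is that a Calder\'on--Zygmund decomposition makes only the \emph{averages} of $X$ on the Whitney balls matter. Since $X$ is bounded, so is the total variance, and the mass decays geometrically along the chain. Using the squared barycenter as a bounded monotone quantity is the discrete form of an energy estimate in~\cite{GR26,DGPR26}. A related variance bound appears in~\cite{AA26}.

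The examples for $m<d$ are built on a network of nested rhombi. Those for $m=d$ are staircase laminates, a device due to Faraco~\cite{F03}.

\section{Notation}

Balls are open, and $LB$ is the ball concentric with $B$ and $L$ times as large. We use
\[
\HH^m_\infty(E):=\inf\Bigl\{\sum_jr_j^m:E\subset\bigcup_jB_{r_j}(x_j)\Bigr\},\qquad
\II^m(E):=\int_{\Gr}\int_\pi\#\bigl(E\cap\Pi_\pi^{-1}(y)\bigr)\dd\HH^m(y)\dd\pi,
\]
where $\mathrm d\pi$ is the invariant probability measure. Lebesgue measure is denoted by $|\cdot|$. Covering and differentiation theorems are used as in~\cite[Chapter~2]{M95}.

If $\sigma^r$ is the push-forward of $\sigma$ under $x\mapsto(x-x_0)/r$, then $[\sigma^r]_1=[\sigma]_r$.

A countable family of functions $0\le\psi_i\in \mathrm C_c^\infty(B_i)$, where $B_i=B_{r_i}(x_i)$, is called \emph{regular} if
\[
\sum_i\psi_i\le1,\qquad\sum_i1_{B_i}\le C_0,\qquad|\nabla^l\psi_i|\le C_0r_i^{-l}\quad(0\le l\le k).
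\]
We fix $C_0=C_0(d,k)$ so large that the following standard families are regular:
\begin{itemize}
\item a single cut-off equal to $1$ on $\frac12B_i$;
\item a partition of unity of $\R^d$ with all radii equal to a given $r$;
\item a \emph{Whitney partition} of an open set $\Omega\ne\R^d$, for which $\sum_i\psi_i=1_\Omega$, $B_i\subset\Omega$, and $\dist(x_i,\R^d\setminus\Omega)\le c_dr_i$.
\end{itemize}

\section{Stopping-time estimates}

Throughout this section $X:\R^d\to V$ is a Borel map with $|X|\le1$. For a nonzero finite positive measure $\mu$ we write $\bar X(\mu):=\mu(\R^d)^{-1}\int X\dd\mu$.

\begin{lemma}\label{lem:step}
Given $\lambda,N>0$, there is $\delta=\delta(d,k,\lambda,N)\in(0,1)$ with the following property. Let $\mu$ be a probability measure concentrated on the unit ball, with $[X\mu]_1\le N$. Let $|X_0|\le1$ and $e(X_0,\pi)\ge\lambda$. Let $\psi_i\ge0$ be countably many Borel functions with $\sum_i\psi_i\le1$, each vanishing outside a ball $B_i=B_{r_i}(x_i)$. If $\HH^m(\Pi_\pi(\bigcup_iB_i))\le\delta$, then
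\begin{equation}\label{eq:step}
\int\Bigl(1-\sum_i\psi_i\Bigr)\dd\mu+\sum_i\Bigl|\int\psi_i(X-X_0)\dd\mu\Bigr|\ge\delta.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that~\eqref{eq:step} fails. It still fails for a large finite subfamily, so we may assume that the family is finite. Identify $\pi$ with $\R^m$ and denote push-forward under $\Pi_\pi$ by a tilde. On the Fourier side, this operation is restriction to $\pi$. The constants below depend only on $d,k,\lambda,N$.

\emph{Step 1: inversion of the equation.} Put $\tau:=(X-X_0)\mu$ and write $\A(X\mu)=\sum_\beta\partial^\beta f_\beta$ with $\sum_\beta|f_\beta|(\R^d)\le2N$. Then
\[
\mathbb A(\xi)X_0\,\hat\mu(\xi)=-\mathbb A(\xi)\hat\tau(\xi)+\sum_{|\beta|<k}\mathrm i^{|\beta|-k}\xi^\beta\hat f_\beta(\xi).
\]
For $\xi\in\pi\setminus\{0\}$ let $a(\xi):=\mathbb A(\xi)X_0/|\mathbb A(\xi)X_0|^2$. Fix $\chi\in\mathrm C_c^\infty(\R^m)$ equal to $1$ on the unit ball. Pairing the equation with $(1-\chi)a$ gives $\tilde\mu=h+T\tilde\tau$, where
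\[
\hat h=\chi\hat\mu+(1-\chi)\sum_{|\beta|<k}\mathrm i^{|\beta|-k}\xi^\beta\langle a,\hat f_\beta\rangle,\qquad
\widehat{T\tilde\tau}=-(1-\chi)\langle a,\mathbb A\hat\tau\rangle.
\]
Expand $\mathbb A(\xi)$ in monomials. Then $T$ is a sum of boundedly many scalar smooth symbols of order $0$, applied to the scalar measures $\langle\A_\alpha X_0,\A_{\alpha'}\tilde\tau\rangle$. Their symbol bounds depend only on $d,k,\lambda$. Hence $T$ is of weak type $(1,1)$, and its kernel $K$ satisfies $|\nabla K(x)|\le C|x|^{-m-1}$ for $x\ne0$; see~\cite[Chapters~I and~VI]{St93}.

The symbols acting on the $f_\beta$ have order at most $-1$. Let $q:=2m/(2m-1)$. The dyadic piece of such a symbol at frequency $2^j$ has a kernel of $L^q$-norm at most $C2^{-j}2^{j/2}$. Summing over $j\ge0$ gives $\|h\|_{L^q}\le C$.

Let $\rho$ be a smooth probability density on $\R^m$, supported in the ball of radius $\min\{1,\min_ir_i\}$ about $0$. Put
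\[
H:=\rho*h=\rho*\tilde\mu-T(\rho*\tilde\tau),\qquad\text{so that}\quad\|H\|_{L^q}\le C.
\]

\emph{Step 2: $H$ is not small in measure.} Fix a real Schwartz function $\zeta$ with $\zeta\ge1$ on $B_2(0)$ and with $\hat\zeta$ supported in $B_{1/2}(0)$. For instance, $\hat\zeta$ can be a large even nonnegative bump. The symbol of $T$ vanishes on the unit ball, so $\int H\zeta=\int(\rho*\tilde\mu)\zeta\ge1$. With $t:=(2\|\zeta\|_{L^1})^{-1}$, H\"older's inequality gives
\[
\tfrac12\le\|\zeta\|_\infty\|H\|_{L^q}\,|\{|H|>t\}|^{1/(2m)}.
\]
Thus $|\{|H|>t\}|\ge c>0$.

\emph{Step 3: $H$ is small in measure.} Let $L:=\delta^{-1/(m+1)}$, which we may assume is at least $4$, and let $G:=\bigcup_i\Pi_\pi(LB_i)$. Vitali's lemma, applied to the balls $\Pi_\pi(LB_i)$, gives $|G|\le(3L)^m\delta=3^m/L$.

Put $\psi_0:=1-\sum_i\psi_i$. Outside $G$ we have $\rho*\tilde\mu=\rho*\widetilde{\psi_0\mu}$, and this function has $L^1$-norm less than $\delta$. Next, with $z_i:=\int\psi_i\dd\tau$, decompose
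\[
\tau=g+\sum_ib_i,\qquad g:=\psi_0\tau+\sum_iz_i\delta_{x_i},\qquad b_i:=\psi_i\tau-z_i\delta_{x_i}.
\]
Then $\sum_i|b_i|(\R^d)\le4$, and $|g|(\R^d)\le2\delta$ because~\eqref{eq:step} fails. Each $\rho*\tilde b_i$ has mean zero and is supported in $\Pi_\pi(2B_i)$. The kernel bound therefore yields
\[
\|T(\rho*\tilde b_i)\|_{L^1(\R^m\setminus G)}\le CL^{-1}|b_i|(\R^d).
\]
Using the weak-type estimate for $T(\rho*\tilde g)$ and Chebyshev's inequality for the other terms, we get $|\{|H|>t\}|\le C(L^{-1}+\delta)$. For small $\delta$ this contradicts Step~2.
\end{proof}

The next lemma shows that localization to much smaller balls damps the right-hand side of the equation.

\begin{lemma}\label{lem:local}
Let $(\psi_i)$ be regular and let $\A\sigma=\sum_{|\beta|<k}\partial^\beta f_\beta$. Then
\begin{equation}\label{eq:local1}
[\psi_i\sigma]_{r_i}\le C(d,k)\Bigl(|\sigma|(B_i)+\sum_\beta r_i^{k-|\beta|}|f_\beta|(B_i)\Bigr).
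\end{equation}
Consequently there is $C_1=C_1(d,k)\ge1$ such that, if $r_i\le\eta r$ for all $i$ and $\eta\le1$,
\begin{equation}\label{eq:local2}
\sum_i[\psi_i\sigma]_{r_i}\le C_1\bigl(|\sigma|(\R^d)+\eta[\sigma]_r\bigr).
\end{equation}
\end{lemma}

\begin{proof}
We use the identity
\[
\psi\,\partial^\beta f=\sum_{\beta'\le\beta}(-1)^{|\beta'|}\binom\beta{\beta'}\partial^{\beta-\beta'}\bigl(f\,\partial^{\beta'}\psi\bigr).
\]
It shows that $\A(\psi_i\sigma)-\psi_i\A\sigma$ is a linear combination of terms $\partial^{\alpha-\beta'}(\A_\alpha\sigma\,\partial^{\beta'}\psi_i)$ with $\beta'\ne0$. Each contributes at most $Cr_i^{|\beta'|}r_i^{-|\beta'|}|\sigma|(B_i)$ to the seminorm. In the same way, the terms of $\psi_i\partial^\beta f_\beta$ contribute at most $Cr_i^{k-|\beta|}|f_\beta|(B_i)$. This proves~\eqref{eq:local1}. To get~\eqref{eq:local2}, sum over $i$ and use $r_i^{k-|\beta|}\le\eta r^{k-|\beta|}$.
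\end{proof}

Now fix $\lambda>0$. Let $N:=4C_1$, take $\delta=\delta(d,k,\lambda,N)$ from Lemma~\ref{lem:step}, and set
\[
\kappa:=\frac{\delta^2}{N},\qquad\gamma:=1-\frac{\delta^2}{12}.
\]
Define
\[
\Phi(\mu):=\bigl(2-|\bar X(\mu)|^2\bigr)\mu(\R^d),\qquad\E(\mu,r):=\Phi(\mu)+\kappa[X\mu]_r,
\]
with $\Phi(0):=0$. Note that $\mu(\R^d)\le\Phi(\mu)\le2\mu(\R^d)$. Call a nonzero measure $\mu$ \emph{degenerate} if $e_m(\bar X(\mu))<\lambda$.

\begin{lemma}\label{lem:decay}
There is $\delta'=\delta'(d,k,\lambda)\in(0,1)$ with the following property. Let $\mu\ne0$ be concentrated on a ball of radius $r$ and not degenerate. Let $\Omega$ be open with $\HH^m_\infty(\Omega)\le\delta'r^m$. Then a Whitney partition of $\Omega$ satisfies
\[
\sum_i\E(\psi_i\mu,r_i)\le\gamma\,\E(\mu,r).
\]
\end{lemma}

\begin{proof}
We may assume that $\mu$ is a probability measure on the unit ball, that $r=1$, and that $S:=[X\mu]_1<\infty$. The projection of $\Omega$ onto any $m$-plane has measure at most $C(m)\delta'$. For small $\delta'$, this measure is at most $\delta$ and every $r_i$ is at most $1/(2C_1)$. By~\eqref{eq:local2},
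\begin{equation}\label{eq:S}
\sum_i[X\psi_i\mu]_{r_i}\le C_1+S/2.
\end{equation}

Let $\mu_i:=\psi_i\mu$ for $i\ge1$ and $\mu_0:=\mu\restr(\R^d\setminus\Omega)$. Let $w_i$ be the mass of $\mu_i$, and put $X_0:=\bar X(\mu)$. Terms with $w_i=0$ are omitted below. The variance identity and the Cauchy--Schwarz inequality give
\begin{align*}
\Delta:=\Phi(\mu)-\sum_{i\ge1}\Phi(\mu_i)
&=\Phi(\mu_0)+\sum_{i\ge0}w_i|\bar X(\mu_i)-X_0|^2\\
&\ge w_0^2+\Bigl(\sum_{i\ge1}w_i|\bar X(\mu_i)-X_0|\Bigr)^2.
\end{align*}
Together with~\eqref{eq:S}, this yields
\[
\E(\mu,1)-\sum_{i\ge1}\E(\mu_i,r_i)\ge\Delta+\kappa(S/2-C_1),\qquad\Delta\ge0.
\]

If $S\le N$, apply Lemma~\ref{lem:step} with a plane $\pi$ such that $e(X_0,\pi)\ge\lambda$. It gives $\Delta\ge\delta^2/2$. Since $\kappa C_1=\delta^2/4$, the energy drops by at least $\delta^2/4$, while $\E(\mu,1)\le3$.

If $S>N$, the energy drops by at least $\kappa S/4=\delta^2S/(4N)$, while $\E(\mu,1)\le3S/N$.

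In both cases the drop is at least $\frac{\delta^2}{12}\E(\mu,1)$.
\end{proof}

Iterating this lemma gives the result from which Theorems~\ref{thm:main} and~\ref{thm:seq} follow.

\begin{proposition}\label{prop:dec}
There are $\varepsilon\in(0,1)$ and $C$, depending only on $d,k,\lambda$, with the following property. For all finite positive measures $\mu,\omega$ with $[X\mu]_1<\infty$ and all $r>0$, there is a countable, possibly empty, family of degenerate measures $\mu_j$ such that $\sum_j\mu_j\le\mu$ and
\[
\Bigl(\mu-\sum_j\mu_j\Bigr)(\{\MM\omega>1\})\le C\Bigl(\frac{\omega(\R^d)}{r^m}\Bigr)^\varepsilon\bigl(\mu(\R^d)+[X\mu]_r\bigr).
\]
\end{proposition}

\begin{proof}
Let $C_2:=(c_d+2)^m$ and $A:=5^mC_2/\delta'$. We prove the following claim by induction on $n\ge0$: if $\mu$ is concentrated on a ball of radius $r$ and $\omega(\R^d)\le A^{-n}r^m$, then there is a family of degenerate measures with $\sum_j\mu_j\le\mu$ and
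\begin{equation}\label{eq:induction}
\Bigl(\mu-\sum_j\mu_j\Bigr)(\{\MM\omega>1\})\le\gamma^n\E(\mu,r).
\end{equation}

If $n=0$ or $\mu=0$, take the empty family. If $\mu$ is degenerate, take the family $\{\mu\}$. Otherwise put $t:=A^{1-n}/C_2$ and $\Omega:=\{\MM\omega>t\}$. This set is open and contains $\{\MM\omega>1\}$. By the $5r$-covering lemma,
\[
\HH^m_\infty(\Omega)\le5^m\omega(\R^d)/t\le\delta'r^m.
\]
Take a Whitney partition of $\Omega$ and points $y_i\notin\Omega$ with $|y_i-x_i|\le c_dr_i$. Since $\MM\omega(y_i)\le t$, the measure $\omega_i:=\omega\restr2B_i$ satisfies
\[
\omega_i(\R^d)\le C_2tr_i^m=A^{1-n}r_i^m.
\]
For the same reason, $\omega(B_s(x))\le C_2ts^m\le s^m$ whenever $x\in B_i$ and $s\ge r_i$. Smaller balls centered in $B_i$ lie in $2B_i$, so
\[
B_i\cap\{\MM\omega>1\}\subset\{\MM\omega_i>1\}.
\]
Apply the inductive hypothesis to each triple $(\psi_i\mu,\omega_i,r_i)$ and take the union of the resulting families. As $\sum_i\psi_i=1$ on $\{\MM\omega>1\}$, the left-hand side of~\eqref{eq:induction} is at most $\gamma^{n-1}\sum_i\E(\psi_i\mu,r_i)$. Lemma~\ref{lem:decay} completes the induction.

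For general $\mu$, let $a:=\omega(\R^d)/r^m$. The cases $a=0$ and $a>1$ are trivial. Otherwise choose $n$ with $A^{-n-1}<a\le A^{-n}$, and apply~\eqref{eq:induction} to each piece of a regular partition of unity of radius $r$. By~\eqref{eq:local2}, the energies of the pieces add up to at most $3(\mu(\R^d)+[X\mu]_r)$. Finally, $\gamma^n\le\gamma^{-1}a^\varepsilon$ with $\varepsilon:=\log(1/\gamma)/\log A$.
\end{proof}

\section{Proofs of the main theorems}

We will use one simple observation twice. If $E\subset\bigcup_jB_{r_j}(x_j)$, then
\begin{equation}\label{eq:cover}
E\subset\{\MM\omega>1\}\qquad\text{for }\omega:=2\sum_jr_j^m\delta_{x_j}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Dividing $X$ by $\Lambda$, we may assume that $|X|\le1$. All barycenters of $X$ lie in $\K$ by convexity, so the family in Proposition~\ref{prop:dec} is empty. The choice $\omega:=\mu/t$ gives~\eqref{eq:maximal}. The choice~\eqref{eq:cover} gives~\eqref{eq:content} with $\HH^m_\infty$ in place of $h_m$.

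To treat $\II^m$, we claim that
\begin{equation}\label{eq:IG}
\mu(E')\le Ct\,\II^m(E')\qquad\text{for every compact }E'\subset\{\MM\mu\le t\}.
\end{equation}
Write $\A\sigma=\sum_\beta\partial^\beta f_\beta$. For $\mu$-a.e.\ $x\in E'$ the following properties hold:
\begin{itemize}
\item $x$ is a $\mu$-Lebesgue point of $X$ and of $1_{E'}$;
\item $|f_\beta|(B_s(x))=O(\mu(B_s(x)))$ as $s\to0$;
\item $0<\mu(B_s(x))\le2^{d+1}\mu(B_{s/2}(x))$ along a sequence $s\to0$.
\end{itemize}
Indeed, if the last one fails then $\mu(B_s(x))=o(s^d)$, which happens only on a $\mu$-null set.

For $s$ in this sequence, let $\psi$ be a regular cut-off for $B_s(x)$ and put $\mu':=\psi\mu/\int\psi\dd\mu$. By~\eqref{eq:local1}, $[X\mu']_s\le N'(d,k)$ for small $s$. Also,
\begin{equation}\label{eq:Leb}
\mu'(\R^d\setminus E')+\int|X-X(x)|\dd\mu'\to0\qquad\text{as }s\to0.
\end{equation}
Let $\delta'':=\delta(d,k,\lambda/2,N')$ and $E'_s:=E'\cap\overline{B_s(x)}$. We show that, for small $s$,
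\[
\HH^m(\Pi_\pi E'_s)\ge\delta''s^m\qquad\text{for all $\pi$ with }e(X(x),\pi)\ge\lambda/2.
\]
If not, cover the compact set $E'_s$ by finitely many balls whose union projects to measure at most $\delta''s^m$. Let the $\psi_i$ be the indicators of a Borel partition of $E'_s$ subordinate to these balls. Then Lemma~\ref{lem:step}, rescaled and with $X_0=X(x)$, contradicts~\eqref{eq:Leb}.

The function $e(X(x),\cdot)$ is $C(d,k)$-Lipschitz and its maximum is at least $\lambda$. So the planes above form a set of measure at least $c(d,k,\lambda)>0$. Therefore
\[
\II^m(E'_s)\ge cs^m\ge ct^{-1}\mu(\overline{B_s(x)}).
\]
By the Vitali--Besicovitch theorem, $\mu$-almost all of $E'$ is covered by disjoint closed balls of this kind. Summing over them proves~\eqref{eq:IG}.

By inner regularity, $\mu(E)\le Ct\,\II^m(E)+\mu(\{\MM\mu>t\})$ for every Borel set $E$. Let $a:=\II^m(E)/r^m$. If $0<a\le1$, take $t:=\mu(\R^d)r^{-m}a^{-1/2}$ and use~\eqref{eq:maximal}. If $a=0$, let $t\to\infty$. The case $a>1$ is trivial. This proves~\eqref{eq:content}, with $\varepsilon/2$ in place of $\varepsilon$; the bound~\eqref{eq:maximal} remains true with this smaller exponent.

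Finally, apply~\eqref{eq:content} to $E=M$. If $h_m(M)=0$, then $\mu=0$. Otherwise choose $r$ with $C(h_m(M)/r^m)^\varepsilon=1/2$. Then $\mu(\R^d)\le[\sigma]_r\le r^k|\A\sigma|(\R^d)$, which is~\eqref{eq:mass}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:seq}]
Fix $\lambda>0$. Apply Proposition~\ref{prop:dec} with $\mu=|\sigma_n|$, with $X$ the polar of $\sigma_n$, and with $r=1$. As $\omega$ take the measure~\eqref{eq:cover} of a cover of $E_n$ whose mass tends to zero. We obtain degenerate measures $\mu_{n,j}$ with $\sum_j\mu_{n,j}\le|\sigma_n|$ and total mass tending to $1$. By a diagonal argument, the same holds with $\lambda=\lambda_n$ for a sequence $\lambda_n\to0$.

Let $\nu_{n,j}\in\mathcal P$ be the law of the polar under the normalization of $\mu_{n,j}$, and put
\[
P_n:=\sum_j\mu_{n,j}(\R^d)\,\delta_{\nu_{n,j}}.
\]
Then $\nu_n-\int\nu'\dd P_n(\nu')\to0$ in total variation. A subsequence of $P_n$ converges weakly* to a probability measure $P$ on $\mathcal P$, and $\nu=\int\nu'\dd P(\nu')$. The function $\nu'\mapsto e_m(\int v\dd\nu'(v))$ is continuous and nonnegative, and its $P_n$-integral is at most $\lambda_n$. Hence it vanishes $P$-a.e.
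\end{proof}

\section{The endpoint exponent}

\subsection{Nested rhombi}

\begin{proof}[Proof of Theorem~\ref{thm:varifold} and of Theorem~\ref{thm:endpoint}(i)]
\emph{Step 1: a planar network.} Choose an integer $Q\ge3$ such that $b:=Q-1$ satisfies $b^p>Q$. In $\R^2$, let $v_j:=Q^{-j}(1,0)$ for even $j\ge0$ and $v_j:=Q^{-j}(0,1)$ for odd $j$. Let $\Gamma_j$ be the rhombus made of the four segments $[y,x]$ with $x=\pm v_j$ and $y=\pm v_{j+1}$. Distinct rhombi meet in at most finitely many points. On such a segment put
\[
u:=\frac{x-y}{|x-y|},\qquad a:=c\Bigl(\frac x{|x|}+b\frac y{|y|}\Bigr),\qquad c:=\sqrt{Q^2+1}.
\]
Since $x\perp y$, we have $a\cdot u=1$. The segments have four distinct slopes, $\pm Q$ and $\pm1/Q$, and the matrix $a\otimes u$ depends only on the slope.

Let $\mu_*:=\sum_jb^j\HH^1\restr\Gamma_j$, which is finite because $b<Q$. One segment contributes $b^ja(\delta_y-\delta_x)$ to $\diver((a\otimes u)\mu_*)$. Adding the four segments of $\Gamma_j$ gives $g_{j+1}-g_j$, where
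\[
g_j:=2c\,b^j\frac{v_j}{|v_j|}(\delta_{v_j}-\delta_{-v_j}).
\]
As $(b/Q)^j\to0$, we have $g_j\to0$ in distributions. Hence $\diver((a\otimes u)\mu_*)=-g_0$.

\emph{Step 2: the varifold.} Write $\R^d=\R^2\times H\times\R^{d-m-1}$ with $H=\R^{m-1}$. Let $\VV$ be the integral varifold with weight
\[
\mu:=\mu_*\times(\mathcal L^{m-1}\restr[-1,1]^{m-1})\times\delta_0.
\]
It has four tangent planes $P_l=\R u_l\oplus H$. On the part with tangent plane $P_l$, let $X$ be equal to
\[
X_l:=a_l\otimes u_l+\Pi_H=\Pi_{P_l}+G_l,\qquad G_l:=(a_l-u_l)\otimes u_l.
\]
By Step~1, $\diver(X\mu)$ is a finite measure carried by the points that lie over $\pm v_0$ or over the boundary of $[-1,1]^{m-1}$. In particular it vanishes in $B_1(0)$.

The multiplicity equals $b^j$ on a set of measure comparable to $Q^{-j}$. Since $b^p>Q$, it is not in $L^{p,\infty}$. Also, $\mu(B_s(0))\ge c'b^js^m$ when $s$ is comparable to $Q^{-j}$, so the density ratios at $0$ diverge.

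\emph{Step 3: the rank condition.} We claim that every matrix in
\[
\K:=\conv\bigl(\{\Pi_P:P\in\Gr\}\cup\{X_1,\dots,X_4\}\bigr)
\]
has rank at least $m$. Such a matrix is $Z=(1-t)S+t\diag(Y,I_H)$, in block form with respect to $H^\perp\oplus H$. Here $S$ is symmetric, $0\le S\le I$, $\tr S=m$, and $\tr Y=1$.

The claim is clear for $t=0$, and for $m=1$ it follows from $\tr Z=1$. Otherwise the $H$-block of $Z$ is positive definite. Its Schur complement is $tY$ plus the Schur complement of the positive semidefinite matrix $(1-t)S+t\Pi_H$. It therefore has positive trace and is nonzero, so $Z$ has rank at least $(m-1)+1$. This proves the claim. Adding zero rows if $D>d$, we obtain Theorem~\ref{thm:endpoint}(i).

\emph{Step 4: the integrand.} Note that $G_l$ is a tangent vector to $\Gr$ at $P_l$, because $a_l-u_l\perp P_l$. Let $0\le\zeta\le1$ be a smooth compactly supported cut-off equal to $1$ near $0$, and let $\eta>0$ be small. In graph coordinates $Z$ around $P_l$ define
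\[
F:=1+\zeta(Z/\eta)\,\eta^2\arctan\bigl(\eta^{-2}\,G_l:Z\bigr),
\]
and set $F:=1$ away from the four planes. Then $F$ is smooth and positive, with $F(P_l)=1$ and $\nabla F(P_l)=G_l$. Thus $B_F(P_l)=X_l$ and $\delta^F\VV=-\diver(X\mu)$.

On the support of the $l$-th perturbation, $P$ is within $O(\eta)$ of $P_l$. There $F=1+O(\eta^2)$ and $\nabla F=sG_l+O(\eta)$ for some $s=s(P)\in[0,1]$. Hence
\[
B_F(P)=(1-s)\Pi_{P_l}+sX_l+O(\eta).
\]
Elsewhere $B_F(P)=\Pi_P$. So $\K_F$ lies in an $O(\eta)$-neighborhood of the compact convex set $\K$. By Step~3, (AC1) holds for small $\eta$.
\end{proof}

\subsection{Staircase laminates}

Now let $m=d$. We say that $R_1,\dots,R_n\in\R^{D\times d}$, with sum $R$, form a \emph{system of index $s$} if:
\begin{itemize}
\item $\sum_it_iR_i$ is injective whenever all $t_i>0$;
\item there are $s_i>0$ with $\sum_is_i=s$ such that no $s_iR-R_i$ is injective.
\end{itemize}

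\begin{lemma}\label{lem:laminate}
Suppose that there is a system of index $s>1$, and let $p>s/(s-1)$. Then there is an admissible triple with $M=B_1(0)$ and $\theta\notin L^{p,\infty}$.
\end{lemma}

\begin{proof}
Replace $R_i$ by $R_i+\eta R$ and $s_i$ by $(s_i+\eta)/(1+n\eta)$, with $\eta>0$ small. This leaves $s_iR-R_i$ unchanged and preserves $p>s/(s-1)$. Now the compact set $\conv\{R_i\}$ consists of injective matrices, and so does a compact convex neighborhood $\K_0$ of it. Let $\mathcal C$ be the open convex cone generated by the interior of $\K_0$.

Put $Y_i:=s_iR-R_i$. For $h>0$ define $Z_0:=R$ and $Z_i:=Z_{i-1}+hY_i$. Then $Z_n=\beta R$ with $\beta:=1+h(s-1)$. For small $h$, the segment $Z_{i-1}+[-1/s_i,h]Y_i$ lies in $\mathcal C$, because its endpoints are $R_i/s_i+O(h)$ and $R+O(h)$. Moreover,
\[
\beta^p\prod_i(1+hs_i)^{-1}=1+h\bigl(p(s-1)-s\bigr)+O(h^2)>1.
\]
Fix such an $h$, and fix $0<\alpha<\prod_i(1+hs_i)^{-1}$ with $\alpha\beta^p>1$.

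We recall the basic lamination step. Let $U$ be a bounded open set and let $\xi$ be a unit vector with $Y_i\xi=0$. Choose a smooth periodic function $\phi$ with $-1/s_i\le\phi'\le h$, such that $\phi'=h$ on an open set whose share of a period is as close as we like to $(1+hs_i)^{-1}$. Choose $\zeta\in\mathrm C_c^\infty(U;[0,1])$ equal to $1$ on an open set that fills most of $U$. For large $J$ put
\[
g(x):=J^{-1}\zeta(x)\phi(Jx\cdot\xi),\qquad w:=(\xi\cdot\nabla g)Y_i-(Y_i\nabla g)\otimes\xi.
\]
Then $\diver w=0$ and $w=\zeta\,\phi'(Jx\cdot\xi)Y_i+O(1/J)$, with no error term where $\zeta$ is locally equal to $1$. So $Z_{i-1}+w$ takes values in $\mathcal C$. It equals $Z_i$ on an open subset of $U$ whose share is as close as we like to $(1+hs_i)^{-1}$.

Perform these $n$ steps in turn, each inside the open set produced by the previous one. This passes from $R$ to $\beta R$ on a share at least $\alpha$. Since $\mathcal C$ is a cone, the cycle can be repeated. We obtain divergence-free fields $w_j\in\mathrm C_c^\infty(B_1(0))$ such that $R+w_j$ takes values in $\mathcal C$ and equals $\beta^jR$ on a set $U_j$ with $|U_j|\ge\alpha^j|B_1(0)|$.

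As $0\notin\K_0$, there is a linear functional $\ell$ with $\ell\ge1$ on $\K_0$. Then $|Z|\le C\ell(Z)$ on $\overline{\mathcal C}$, and $\K:=\overline{\mathcal C}\cap\{\ell=1\}$ is a compact convex set of injective matrices. Compactly supported divergence-free fields have mean zero, so the fields $R+w_j$ are bounded in $L^1(B_1(0))$. Therefore
\[
\sigma:=\sum_{j\ge1}j^{-2}(R+w_j)1_{B_1(0)}
\]
is integrable and takes values in $\overline{\mathcal C}$. Its divergence is a multiple of the finite measure $\diver(R1_{B_1(0)})$. Put $\theta:=\ell(\sigma)$ and $X:=\sigma/\theta\in\K$. On $U_j$ we have $\theta\ge j^{-2}\beta^j\ell(R)$. Since $\alpha\beta^p>1$, it follows that $\theta\notin L^{p,\infty}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:endpoint}(ii) and (iii)]
A system of index $s$ in $\R^{D\times d}$ gives one of index $s+1$ in $\R^{(D+1)\times(d+1)}$: take the matrices $\diag(R_i,0)$ and $\diag(0,1)$, the last with $s_{n+1}=1$. By Lemma~\ref{lem:laminate}, it is therefore enough to find a system of index $n$ in $\R^{n\times2}$ for each $n\ge2$, and a system of index greater than $3$ in $\R^{3\times3}$.

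For the first, let $u_1,\dots,u_n\in\R^2$ be pairwise linearly independent. With the standard basis $\mathbf e_j$ of $\R^n$, put
\[
R:=\sum_j\mathbf e_j\otimes u_j,\qquad R_i:=R-(n-1)\,\mathbf e_i\otimes u_i.
\]
Then $\sum_iR_i=R$, and $R-R_i$ has rank one, so we may take $s_i=1$. If all $t_i>0$ and $\sum_it_i=1$, the $j$-th row of $\sum_it_iR_i$ is $(1-(n-1)t_j)u_j$. At most $n-2$ of these rows vanish, so the matrix is injective.

For the second, let $\xi_1,\dots,\xi_4$ be the vertices of a regular tetrahedron inscribed in the unit sphere. Let
\[
O_iz:=(\xi_i\cdot z)\xi_i+\xi_i\times z
\]
be the quarter turn about $\xi_i$. Then $\sum_iO_i=\frac43I$.

We check that every convex combination $\sum_it_iO_i$ is invertible. Suppose that it annihilates some $z\ne0$. Taking the scalar product with $z$ shows that $\xi_i\perp z$ whenever $t_i>0$. The vector $v:=\sum_it_i\xi_i$ then satisfies $v\perp z$ and $v\times z=0$, so $v=0$. This forces all $t_i$ to equal $1/4$. But then $z$ is orthogonal to every $\xi_i$, a contradiction.

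By compactness, the convex combinations of $R_i:=O_i-\eta I$ are still invertible for small $\eta>0$. Here $R=(\frac43-4\eta)I$ and $R_i\xi_i=(1-\eta)\xi_i$. So this system has index
\[
4\,\frac{1-\eta}{\frac43-4\eta}=3\,\frac{1-\eta}{1-3\eta}>3.\qedhere
\]
\end{proof}

\subsection{The two remaining cases}

\begin{proof}[Proof of the estimate in Theorem~\ref{thm:endpoint}]
Let $\sigma:=X\mu$. In both cases $\theta$ is comparable to $|\sigma|$. If $d=1$, then $\sigma$ is an integrable function of bounded variation, so $\|\sigma\|_\infty\le|\sigma'|(\R)$.

For $m=d=D=2$ we use the classical Neumann series for the Beltrami equation; see~\cite{AIM09}, and~\cite{GRS24} for related planar estimates. The determinant has a fixed sign on $\K$. After changing the sign of one row, we may assume that it is positive. Mollification preserves the cone over $\K$, so by Fatou's lemma we may also assume that $\sigma$ and $\diver\sigma$ are smooth and lie in $L^1\cap L^\infty$.

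Identify $\R^2$ with $\mathbb C$ and write $\sigma\xi=f\xi+g\bar\xi$. Then $\det\sigma=|f|^2-|g|^2$ and $\diver\sigma=2\bar\partial f+2\partial g$. By compactness of $\K$, we have $g=bf$ with $\|b\|_\infty\le b_0<1$, where $b_0$ depends only on $\K$. Let $\mathcal S$ be the Beurling transform and put $Tf:=-\mathcal S(bf)$. Then
\[
f=Tf+h,\qquad h:=\frac1{2\pi z}*\diver\sigma,\qquad\|h\|_{L^{2,\infty}}\le C\|\diver\sigma\|_{L^1}.
\]
The norm of $\mathcal S$ on $L^q$ tends to $1$ as $q\to2$. So $T$ has norm at most some $b_1<1$ on $L^q$ for all $q$ near $2$. By real interpolation, $T^j$ has norm at most $Cb_1^j$ on $L^{2,\infty}$. Since $f\in L^2$, we have $f=\sum_{j\ge0}T^jh$. Therefore $\|\sigma\|_{L^{2,\infty}}\le C\|\diver\sigma\|_{L^1}$.
\end{proof}

\end{document}
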